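\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=2.5cm,bottom=2.5cm,left=3cm,right=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\res}{\operatorname{res}}

\title{Generators and relations for Hilbert modular forms over all real-quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F41, 14G35}

\begin{document}

\begin{abstract}
We prove that the graded ring of Hilbert modular forms for any real-quadratic field $K \ne \Q(\sqrt5)$ has generators of weight at most $9$ and relations of weight at most $18$. This answers a question of Williams. Both bounds are attained whenever the fundamental unit has norm $-1$. If the discriminant exceeds $12$, the bounds hold for every arithmetic subgroup of $SL_2(K)$.
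\end{abstract}

\maketitle

\section{Introduction}

This note concerns the weights needed to present the ring $M_*(\Gamma_K)$ of Hilbert modular forms of integral parallel weight, where $K$ is a real-quadratic field of discriminant $d_K$ and $\Gamma_K = SL_2(\OO_K)$. These rings have mostly been studied one field at a time: $\Q(\sqrt5)$ and $\Q(\sqrt3)$ by Gundlach \cite{Gu1,Gu2}, $\Q(\sqrt2)$ by Hammond \cite{Ha} and M\"uller \cite{Mue}, $\Q(\sqrt{13})$ by van der Geer and Zagier \cite{GZ}, $\Q(\sqrt{17})$ by Hermann \cite{He} and Mayer \cite{Ma}, and $\Q(\sqrt6)$ by van der Geer \cite{G1}. Williams \cite{W} computed the rings for $\Q(\sqrt{29})$ and $\Q(\sqrt{37})$. In both cases he found generators of weight at most $9$ and relations of weight at most $18$. By analogy with the bounds of Voight and Zureick-Brown \cite{VZ} for modular curves, he asked whether this is so for every $K \ne \Q(\sqrt5)$. We show that it is.

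\begin{thm}\label{main}
Suppose either that $\Gamma = \Gamma_K$ and $K \ne \Q(\sqrt5)$, or that $d_K > 12$ and $\Gamma \subset SL_2(K)$ is any subgroup commensurable with $\Gamma_K$.

(i) The ring $M_*(\Gamma)$ is generated by forms of weight at most $9$, and the ideal of relations among minimal generators is generated in weights at most $18$.

(ii) If $\Gamma = \Gamma_K$ and the fundamental unit has norm $-1$, then a generator of weight $9$ and a relation of weight $18$ are necessary.
\end{thm}

Part (ii) applies to every prime discriminant $p > 5$. The field $\Q(\sqrt5)$ is a true exception, since it needs a generator of weight $15$ and a relation of weight $30$. We do not determine the exact top weight when the fundamental unit has norm $+1$.

The earlier general results that we know of concern the subring of even weight. Its Hilbert series and ring-theoretic properties were studied by Thomas and Vasquez \cite{TV}; see \cite{A,Lo} for recent computations with level. That subring is the canonical ring of the Baily-Borel compactification, which for $\Gamma_K$ with $d_K > 12$ is a stable surface of index $3$. Theorem 6.1 of Liu and Rollenske \cite{LR} therefore gives generators of weight at most $56$ for it.

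The proof does not construct generators. We first show that the forms of weight four have common zeros only at the elliptic points of type $(3;1,1)$. This adapts the classical method of restricting a bicanonical system to a canonical curve \cite{Fra,CFHR}. A duality argument in the spirit of Green \cite{Gr} then reduces the theorem to a statement about Taylor expansions at those points. The obstructions to that statement are compact curves of small degree. We exclude them with the Hodge index theorem, the Schwarz lemma and the volume formula for Shimura curves. Part (ii) comes from restriction to the diagonal, as used in \cite{W}.

\section{Hilbert modular forms}

\textbf{2.1 Groups and surfaces.} Standard facts about Hilbert modular surfaces are taken from \cite{Fr,G2}. Let $\Gamma \subset SL_2(K)$ be commensurable with $\Gamma_K$. We may assume $-1 \in \Gamma$, since $-1$ acts trivially in parallel weight. Write $R = \bigoplus R_k = M_*(\Gamma)$ and $r_k = \dim R_k$, and let $I_m$ be the ideal generated by $R_1,\dots,R_m$. A product of subspaces means the span of the products.

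Let $X = \mathrm{Proj}\,R$ be the Baily-Borel compactification of $\Gamma \backslash \HH^2$. Choose a neat normal subgroup $\widetilde\Gamma \subset \Gamma$ of finite index, with compactification $\tX$. Then $X = \tX/G$, where $G = \Gamma/\{\pm1\}\widetilde\Gamma$ acts freely outside a finite set. The normal projective surface $\tX$ is smooth away from its cusps. It carries an ample $G$-line bundle $\OO(1)$ of forms of weight one, and $\omega_{\tX} = \OO(2)$. For a $G$-stable subscheme $V \subseteq \tX$ we abbreviate
$$H^i(V,k) = H^i(V,\OO_V(k))^G.$$
Taking invariants is exact and preserves perfect pairings.

Let $L$ be the $\Q$-divisor class on $X$ given by $\OO(1)$, and put $v = L^2$. The group $\Gamma$ preserves a lattice in $K^2$, so up to conjugation it lies in a group $\Gamma^* = SL(\OO_K \oplus \mathfrak a)$. We call the groups $\Gamma^*$ \textbf{maximal} and mark objects attached to them with a star. Siegel's volume formula gives $v = [\Gamma^*:\Gamma]\,\zeta_K(-1)$. If $B$ is a divisor on $X$ that avoids the cusps, we write $\tB$ for its pullback to $\tX$. The Hodge index theorem says that
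\begin{equation}\label{hodge} B^2 \le (L \cdot B)^2/v. \end{equation}

\textbf{2.2 Cohomology.} We use the vanishing theorem of Mumford and Ramanujam \cite{Mu,Ra}: if $\mathcal N$ is a nef and big line bundle on a normal complex projective surface, then $H^1(\mathcal N^{-1}) = 0$, and dually $H^1(\omega \otimes \mathcal N) = 0$.

\begin{lem}\label{coh}
We have $H^0(\tX,k) = R_k$, and $H^2(\tX,k)$ is dual to $R_{2-k}$. The space $H^1(\tX,k)$ is zero for $k \ne 1$ and has even dimension for $k=1$.
\end{lem}
\begin{proof}
The first sentence is Koecher's principle and Serre duality. For $k<0$ the vanishing theorem applies. The space $H^1(\tX,\OO)$ injects into $H^1(\OO)$ of a resolution, which is zero because Hilbert modular surfaces are regular. Duality gives the cases $k \ge 2$. It also shows that the cup product $H^1(\tX,1) \times H^1(\tX,1) \to H^2(\tX,2) = \C$ is perfect, and this pairing is alternating.
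\end{proof}

\textbf{2.3 Forced zeros.} From here to the end of section 5 we assume that $d_K > 12$, or that $d_K = 12$ and $\Gamma = \Gamma_K$. All elliptic points then have order $2$ or $3$, except for a single point of order $6$ when $d_K = 12$ (see \cite{P}). That point is fixed by $\left(\begin{smallmatrix} 0 & -1 \\ 1 & \sqrt3 \end{smallmatrix}\right)$, which rotates the two factors of $\HH^2$ in opposite directions. Call an elliptic point \textbf{special} if it has order $3$ and its stabilizer acts on the tangent space by scalars. Let $\Sigma \subset X$ be the set of special points. All other elliptic points are rational double points.

Above each $p \in \Sigma$ fix a point of $\tX$. Choose coordinates $x,y$ there in which the stabilizer acts linearly, and a local generator of $\OO(1)$ with square $dx \wedge dy$. A form $h \in R_k$ becomes a power series whose monomials all have degree congruent to $-k$ mod $3$. Let $J_{k,p}$ be the space of homogeneous polynomials of the degree $d \in \{0,1,2\}$ with $d \equiv -k$, and let $j_p h \in J_{k,p}$ be the part of $h$ of that degree. Thus $j_p h$ is linear in weights $2$ and $5$, constant in weights $3$ and $6$, and quadratic in weight $4$. We obtain maps
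$$j = (j_p)_p : R_k \longrightarrow J_k = \bigoplus_{p \in \Sigma} J_{k,p}.$$
They are multiplicative if products of polynomials are taken modulo $(x,y)^3$.

Let $\pi : Y \to X$ be the minimal resolution of the elliptic points. The cusps are not resolved; they are Gorenstein singularities, so $K_Y$ is Cartier. As in lemma \ref{coh} we have $H^1(Y,\OO_Y) = H^1(Y,K_Y) = 0$. Above $p \in \Sigma$ lies one curve $F_p \cong \mathbb P^1$, with $F_p^2 = -3$, and
\begin{equation}\label{KY}
K_Y = \pi^*(2L) - \tfrac13 \sum_{p \in \Sigma} F_p, \qquad K_Y \cdot F_p = 1, \qquad K_Y^2 = 4v - \tfrac13 |\Sigma|.
\end{equation}
The forced zeros give $H^0(Y,K_Y) = R_2$ and $H^0(Y,2K_Y) = R_4$. In both cases restriction to $F_p$ is the map $j_p$.

Suppose $B$ is an effective divisor on $X$ that avoids the cusps, and that $\tB$ has multiplicity $b_p$ at the points above $p$. The strict transform $B^Y$ on $Y$ satisfies $B^Y \cdot F_p = b_p$, so
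\begin{equation}\label{strict} K_Y \cdot B^Y = 2L \cdot B - \tfrac13 \sum_{p \in \Sigma} b_p. \end{equation}
Finally, let $m = [\Gamma^*:\Gamma]$. The map $X \to X^*$ has degree $m$ and sends $\Sigma$ into $\Sigma^*$. Therefore
\begin{equation}\label{cover} K_Y^2 \ge m K_{Y^*}^2, \end{equation}
and in the case of equality $\Sigma \to \Sigma^*$ is surjective. \\

\textbf{2.4 Small discriminants.} The Eisenstein series of weight two are holomorphic and take arbitrary values at the cusps. Hence $r_2$ is the number of cusps plus the geometric genus of a resolution of $X$. We need the following values, where $a_3$ is the number of all elliptic points of order three for $\Gamma_K$ (see \cite{P,Hi}).
$$\begin{array}{c|ccccccc}
d_K & 12 & 13 & 17 & 21 & 24 & 28 & 33 \\ \hline
12\,\zeta_K(-1) & 2 & 2 & 4 & 4 & 6 & 8 & 12 \\
a_3 & 2 & 4 & 2 & 5 & 3 & 4 & 3
\end{array}$$

\begin{lem}\label{small}
(i) A maximal group has $r_2 = 1$ if and only if it is conjugate to $\Gamma_K$ with $d_K$ in the table.

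(ii) We have $v \ge 1/3$, unless $\Gamma$ is conjugate to $\Gamma_K$ with $d_K \in \{12,13\}$. In those cases $v = 1/6$.
\end{lem}
\begin{proof}
(i) The condition means that $K$ has class number one and that the geometric genus is zero. By the classification of Hilbert modular surfaces (\cite{HZ}; \cite{G2}, chapter VII), the geometric genus is zero exactly for the principal genus with $d_K = 5,8,12,13,17,21,24,28,33,60$ and for the other genus with $d_K = 12$. The field of discriminant $60$ has class number two.

(ii) By \eqref{KY}, $12v$ is an integer. For $d_K \ge 21$ we have $\zeta_K(-1) = d_K^{3/2}\zeta_K(2)/4\pi^4 > d_K^{3/2}/360 > 1/4$. The remaining fields are in the table, and $\Q(\sqrt{13})$ has narrow class number one.
\end{proof}

\section{Two kinds of restrictions}

\textbf{3.1 Restricting to a canonical curve.} Let $\Sigma_0 = \{p \in \Sigma : j_p(R_2) = 0\}$. Fix a form $e \in R_2$ that is nonzero at every cusp and has $j_p e \ne 0$ for every $p \in \Sigma \setminus \Sigma_0$. Let $C$ be its divisor on $X$ and let $C_Y \in |K_Y|$ be its divisor on $Y$. The curve $C_Y$ lies in the smooth locus of $Y$, but it may be reducible and nonreduced.

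\begin{prop}\label{free}
The divisor $K_Y$ is nef, the system $|2K_Y|$ has no base points, and $r_4 = r_2 + K_Y^2 + 1$. In particular, for each $p \in \Sigma$ the quadratic forms in $j_p(R_4)$ have no common zero on $\mathbb P^1$.
\end{prop}
\begin{proof}
Suppose an irreducible curve has negative degree against $K_Y$. It is then a component of $C_Y$ with negative self-intersection, so it is a $(-1)$-curve. It must be $B^Y$ for a component $B$ of $C$. By \eqref{strict} and \eqref{hodge},
$$0 < C \cdot B = -1 + \tfrac13 \sum b_p \le -1 + \tfrac13 \sum b_p^2 \le B^2 \le (C \cdot B)^2 / C^2.$$
Thus $C \cdot B \ge C^2$. Since $C$ is ample, $B = C$, and the weak inequalities are all equalities. It follows that every $b_p$ is $1$ and that $B^Y$ meets no exceptional curve other than the $F_p$. So $C_Y$ is a single $(-1)$-curve. This gives $K_Y^2 = -1$, $r_2 = 1$ and $|\Sigma| = 12v+3$. For a maximal group this contradicts lemma \ref{small} and the table. Hence $K_{Y^*}$ is nef. By \eqref{cover} we have $K_Y^2 \ge 0$ for every $\Gamma$, so $K_Y$ is nef as well.

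Next let $C_Y = D_1 + D_2$ with $D_1,D_2$ effective and nonzero. By adjunction, $D_1 \cdot D_2 = K_Y \cdot D_1 - D_1^2$ is even. We have $0 \le K_Y \cdot D_1 \le K_Y^2$. The index theorem therefore gives $D_1 \cdot D_2 \ge 0$, with equality only if $D_1$ is numerically equivalent to some $tK_Y$. In that case $0<t<1$ and $t(1-t)K_Y^2 = 0$, so $K_Y^2 = 0$. But then $\Sigma \ne \emptyset$ by \eqref{KY}, and $t = D_1 \cdot F_p$ is an integer, which is absurd. Hence $D_1 \cdot D_2 \ge 2$; that is, $C_Y$ is numerically $2$-connected.

By theorem 3.3 of \cite{CFHR}, a numerically $2$-connected Gorenstein curve has $h^0(\OO) = 1$, and its dualizing sheaf is globally generated unless the curve is $\mathbb P^1$. Here $\omega_{C_Y} = \OO(2K_Y)|_{C_Y}$, and the arithmetic genus is $K_Y^2+1 \ge 1$. Since $H^1(Y,K_Y) = 0$, we have $R_4/eR_2 = H^0(\omega_{C_Y})$. This gives the formula for $r_4$ and shows that $|2K_Y|$ has no base points on $C_Y$. The form $e^2$ has no zeros elsewhere.
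\end{proof}

\begin{lem}\label{few}
$|\Sigma_0| < 3v$.
\end{lem}
\begin{proof}
The set $\Sigma_0$ maps into $\Sigma_0^*$, so we may assume that $\Gamma$ is maximal. The curves $F_p$ with $p \in \Sigma_0$ are fixed components of $|K_Y|$. Since $K_Y$ is nef,
$$|\Sigma_0| \le K_Y^2 = 4v - |\Sigma|/3.$$
If $|\Sigma_0| \ge 3v$, this forces $\Sigma_0 = \Sigma$ and $K_Y^2 = |\Sigma| > 0$. Every other component of a member of $|K_Y|$ then has degree zero against $K_Y$. By the index theorem such curves do not move, so $r_2 = 1$. By lemma \ref{small} we may take $\Gamma = \Gamma_K$. Then $e(\tau,\tau)$ is a nonzero multiple of $E_4(\tau)$, which has a simple zero at $\rho = \exp(2\pi i/3)$. The special point $(\rho,\rho)$ is therefore not in $\Sigma_0$, a contradiction.
\end{proof}

\textbf{3.2 Restricting to the common zeros of two forms.} Let $f_1,f_2 \in R$ have positive weights $k_1,k_2$. Suppose that $f_1$ is nonzero at the cusps and that the scheme $W = \{f_1 = f_2 = 0\} \subset \tX$ is finite. Put $w = k_1+k_2+2$. The spaces $T_k = H^0(W,k)$, $k \in \Z$, form a graded ring $T$. Let $Q_k \subseteq T_k$ be the image of $R_k$. Let $A_k \subseteq T_k$ be the image of $H^0(D,k)$, where $D \subset \tX$ is the divisor of $f_1$.

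\begin{lem}\label{dual}
(i) For $k \ne w-1$, the kernel of $R_k \to T_k$ is $f_1R_{k-k_1} + f_2R_{k-k_2}$.

(ii) For $k \ne k_1+1$ we have $Q_k = A_k$.

(iii) There is a linear form $\res : T_w \to \C$ for which the pairings $T_k \times T_{w-k} \to \C$, $(s,t) \mapsto \res(st)$, are perfect, and $A_k^{\perp} = A_{w-k}$.
\end{lem}
\begin{proof}
By lemma \ref{coh}, $R_k \to H^0(D,k)$ is surjective for $k \ne k_1+1$. Its kernel is $f_1R_{k-k_1}$. Parts (i) and (ii) now follow from the exact sequence
$$0 \to H^0(D,k-k_2) \xrightarrow{\,f_2\,} H^0(D,k) \to T_k \xrightarrow{\,\delta\,} H^1(D,k-k_2).$$
By adjunction, $\omega_D = \OO_D(k_1+2)$ and $\omega_W = \OO_W(w)$. Let $\res$ be the trace map of $W$, which is $\delta$ followed by the trace map of $D$. Duality on $W$ says that the pairings are perfect. Duality on $D$ identifies $\delta(s)$ with the linear form $t \mapsto \res(st)$ on $H^0(D,w-k)$. Hence $A_k = \ker\delta = A_{w-k}^{\perp}$.
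\end{proof}

\section{The graded ring when $K_Y^2 > 0$}

In this section $K_Y^2 > 0$. Then $4v \ge 1$, so lemma \ref{small} gives $v \ge 1/3$ and $d_K > 12$. All elliptic points have order $2$ or $3$, and $6L$ is Cartier. The first two lemmas compare $R_k$ with $J_k$.

\begin{lem}\label{jets}
The map $j : R_k \to J_k$ is surjective for $k=6$ and for all $k \ge 8$.
\end{lem}
\begin{proof}
Blow up the points of $\tX$ above $\Sigma$. Let $F$ be the exceptional divisor and $\Lambda$ the pullback of the class of $\OO(1)$. By proposition \ref{free}, $4\Lambda - 2F$ is globally generated. So $2\Lambda - F$ is nef, and its square is $|G|\,K_Y^2 > 0$. The canonical class is $2\Lambda + F$, and
$$k\Lambda - (d+1)F = (2\Lambda + F) + (d+2)(2\Lambda - F) + (k-2d-6)\Lambda.$$
If $k \ge 2d+6$, the vanishing theorem shows that the left side has no $H^1$. Sections of $\OO(k)$ then have arbitrary Taylor expansions through degree $d$ at the points above $\Sigma$. Take $d \in \{0,1,2\}$ with $d \equiv -k$ mod $3$ and pass to invariants.
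\end{proof}

\begin{lem}\label{support}
If $k \ge 10$ and $h \in R_k$ satisfies $jh = 0$, then $h \in I_4$.
\end{lem}
\begin{proof}
Apply section 3.2 to two general forms $f_1,f_2 \in R_4$, so $w = 10$. By proposition \ref{free} and Bertini's theorem, $W$ consists of two parts. One part $W_0$ is reduced and consists of free $G$-orbits on which $e \ne 0$. The other part lies above $\Sigma$. At $p \in \Sigma$ the quadratic forms $j_pf_1,j_pf_2$ are coprime, so the local ideal of $W$ contains $(x,y)^3$ and the local ring is $\C[x,y]/(j_pf_1,j_pf_2)$. In particular, $h$ vanishes on the second part. Also, $T_0$ is the algebra of functions on the finite set $W/G$.

We note for later use that if $\Sigma = \emptyset$, then $K_Y^2 = 4v \ge 2$, and so $r_4 \ge r_2+3$.

Let $\lambda$ be a linear form on $R_k$ that kills $I_4 \cap R_k$. We must show that $\lambda(h) = 0$. By lemma \ref{dual}, $\lambda = \res(s\,\cdot)$ for some $s \in T_{-n}$, where $n = k-10$. It is enough to show that $s$ can be chosen to vanish on $W_0$. For $1 \le a \le 4$ the space $sQ_a$ is orthogonal to $Q_{k-a}$. Neither $k-a$ nor $a-n$ equals $5$, so lemma \ref{dual} gives
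\begin{equation}\label{shift} sQ_a \subseteq Q_{a-n} \qquad (1 \le a \le 4). \end{equation}

Case 1: $n>0$. Iterating \eqref{shift} gives $s^iQ_4 \subseteq Q_{4-in}$ for $i = \lceil 4/n \rceil$, and the right side is $0$ or $\C$. Suppose $s^iQ_4 \ne 0$. Then $s$ is a unit of $T$, and $Q_4$ is spanned by a unit. Forms of weight four vanish on $\Sigma$, so $\Sigma = \emptyset$. But $r_4 = \dim Q_4 + 2 = 3$, which contradicts $r_4 \ge r_2+3$. Therefore $s^ie^2 = 0$, and $s$ vanishes on $W_0$. \\

Case 2: $n=0$. Since $\res(Q_{10}) = 0$, we may change $s$ by a constant. So it is enough to show that $s$ is constant on $W_0$. If it is not, then some polynomial in $s$ is an idempotent $\iota$ that is not constant on $W_0$. By \eqref{shift}, $R_2 = Q_2$ is the direct sum of $U = \iota Q_2$ and $V = (1-\iota)Q_2$. Both summands are nonzero because $e$ has no zeros on $W_0$. The nonzero space $UV \subseteq R_4$ maps to zero in $T_4$, so
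$$UV \subseteq \C f_1 + \C f_2.$$

At a point $p \in \Sigma$, one of $j_p(U)$ and $j_p(V)$ is zero, so $j_p(UV) = 0$. This is impossible since $j_pf_1$ and $j_pf_2$ are independent. Thus $\Sigma = \emptyset$. If $U$ or $V$ had dimension greater than one, then $f_1$ and $f_2$ would have a common factor of weight two, and $W$ would not be finite. So $r_2 = 2$ and $r_4 \ge 5$. But then a general two-dimensional subspace of $R_4$ meets the three-dimensional space $R_2R_2$ only in zero. This is a contradiction.
\end{proof}

Weights $10$, $11$ and $13$ require information about $j(R_5)$, which can be smaller than $J_5$. The next lemma is an equivariant version of the argument for the curve embedding theorem in \cite{CFHR}. We view a tangent vector at the chosen point above $p$ as a linear form on $J_{2,p} = J_{5,p}$.

\begin{lem}\label{curve}
Let $S \subseteq \Sigma$ be nonempty. Suppose that $t_p$, $p \in S$, are nonzero tangent vectors with $t_p(j_pe) = 0$, and that
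$$\sum_{p \in S} t_p(j_ph) = 0 \quad \text{for all } h \in R_5.$$
Let $Z \subset \tC$ be the union of the $G$-orbits of the subschemes of length two defined by the $t_p$. Then there is a divisor $0 < B \le C$ with $Z \subset \tB$, and an equivariant injection $\II_Z\OO_{\tB}(5) \to \omega_{\tB}$ whose cokernel has finite length $c\,|G|$. We have $c \in \frac12\Z_{\ge0} + \frac13\Z_{\ge0}$, and $\beta = L \cdot B$ satisfies
\begin{equation}\label{ineq}
3\beta - \beta^2/v \le 3\beta - B^2 = \tfrac23|S| - c, \qquad 0 < \beta \le 2v.
\end{equation}
\end{lem}
\begin{proof}
By lemma \ref{coh}, $R_5$ surjects onto $H^0(\tC,5)$. So $t = \sum t_p$ is a nonzero linear form on $H^0(Z,5)$ that kills the image of $H^0(\tC,5)$. It therefore comes from a linear form on $H^1(\tC,\II_Z(5))^G$. By Serre duality this is a nonzero equivariant map $\varphi : \II_Z(5) \to \omega_{\tC}$.

The annihilator of $\varphi$ defines a $G$-stable subdivisor $\tB$ of $\tC$. By lemma 2.4 of \cite{CFHR} (automatic adjunction), $\varphi$ factors through a generically surjective map $\II_Z\OO_{\tB}(5) \to \omega_{\tB}$. This map is generically an isomorphism, so it is injective with finite cokernel.

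Since $\II_Z\OO_{\tB} = \II_{Z \cap \tB}\OO_{\tB}$, the map $\varphi$ extends to $\II_{Z \cap \tB}(5)$. Hence $t$ factors through $H^0(Z \cap \tB,5)$. A reduced orbit above $\Sigma$ has no invariant sections of weight $5$, while every $t_p$ is nonzero. Therefore $Z \cap \tB = Z$.

The scheme $Z$ has length $\frac23|S|\,|G|$, and $\omega_{\tB}$ has degree $(2\beta + B^2)|G|$. Comparing Euler characteristics gives the equality in \eqref{ineq}. The inequalities follow from \eqref{hodge} and $L \cdot C = 2v$. The statement about $c$ holds because stabilizers of points of $\tB$ have order at most three.
\end{proof}

\begin{lem}\label{linear}
Let $p \in \Sigma$. Either $j_p(R_2) + j_p(R_5)$ contains all linear forms in $x,y$, or else $p \notin \Sigma_0$ and $j_p(R_3) \ne 0$.
\end{lem}
\begin{proof}
Suppose that a nonzero tangent vector kills $j_p(R_2)$ and $j_p(R_5)$. Apply lemma \ref{curve} with $S = \{p\}$. Every curve on $X$ has degree in $\frac16\Z_{>0}$ against $L$. \\

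Case 1: $\beta = 1/6$. We show that this cannot happen. The divisor $B$ is reduced and irreducible. By \eqref{ineq} and \eqref{hodge}, $c = \frac16 + B^2 \le \frac16 + \frac1{12} < \frac13$. So $c=0$ and $B^2 = -\frac16$, and therefore $\deg\omega_{\tB} = |G|/6 = \deg\OO_{\tB}(1)$.

Let $N$ be the normalization of $\tB$. Each of its components lifts to a nonconstant map from its universal cover to $\HH^2$, so that cover is $\HH$. The Chern form of $\OO(2)$ is $1/2\pi$ times the sum of the hyperbolic area forms of the two factors. The Schwarz-Pick lemma and the Gauss-Bonnet formula give
$$\deg\OO_{\tB}(2) \le 2\deg\omega_N \le 2\deg\omega_{\tB}.$$
Equality holds throughout. So $\tB$ is smooth, and its preimage in $\HH^2$ is a disjoint union of graphs $\{(\tau,g\tau)\}$ with $g \in SL_2(\mathbb R)$. The stabilizer $\Gamma_B \subset \Gamma$ of one graph is a cocompact Fuchsian group of area $2\pi/6$. As its elliptic points have order $2$ or $3$, its signature is $(0;2,2,2,3)$. In particular $\Gamma_B/\{\pm1\}$ is generated by involutions.

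The Galois conjugate of $\gamma \in \Gamma_B$ is $\gamma' = \chi(\gamma)\,g\gamma g^{-1}$ for a character $\chi : \Gamma_B/\{\pm1\} \to \{\pm1\}$. At its fixed point, an involution $\gamma$ acts on the fibre of $\OO(1)$ by $\chi(\gamma)(\pm i)^2 = -\chi(\gamma)$. It acts on the fibre of $\omega_{\tB}$ by $-1$. Since $c=0$, the bundles $\OO_{\tB}(5)$ and $\omega_{\tB}$ are equivariantly isomorphic away from $Z$. Hence $\chi(\gamma) = 1$, and $\chi$ is trivial.

It follows that all traces in $\Gamma_B$ are rational integers. By Takeuchi's criterion \cite{T}, $\Gamma_B$ has finite index in the norm one group of a maximal order in an indefinite quaternion algebra over $\Q$. This algebra is a division algebra because $\Gamma_B$ is cocompact, so at least two primes $\ell$ ramify in it. The area of $\Gamma_B$ is therefore at least $\frac{\pi}{3}\prod_\ell(\ell-1) \ge \frac{2\pi}{3}$, a contradiction. \\

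Case 2: $\beta \ge 1/3$. The concave function $3\beta - \beta^2/v$ takes the values $1 - \frac1{9v}$ and $2v$ at the ends of the interval $[\frac13,2v]$. Both exceed $\frac23$ if $v > \frac13$. So \eqref{ineq} forces $v = \frac13$. By \eqref{KY} and lemma \ref{few} we get $K_Y^2 = 1$, $\Sigma = \{p\}$ and $\Sigma_0 = \emptyset$.

The curve $\tC$ is then smooth above $p$, so $C-B$ avoids $p$. By \eqref{strict}, $2L \cdot (C-B) = \frac43 - 2\beta$ is an integer, and it lies in $[0,\frac23]$. Thus $B=C$, and \eqref{ineq} gives $c=0$. This means that $\II_Z \cong \OO_{\tC}(-1)$. So $Z$ is the zero scheme of a section $\theta \in H^0(\tC,1) = R_1$.

Every form of weight four vanishes on $Z$. Hence multiplication by $\theta$ identifies $H^0(\tC,3)$ with $H^0(\tC,4) = R_4/eR_2$, which has dimension two. By proposition \ref{free}, some $f \in R_4$ vanishes to order exactly two along $\tC$ above $p$. Then $f/\theta \in H^0(\tC,3)$ is nonzero above $p$. The cokernel of $R_3 \to H^0(\tC,3)$ is $H^1(\tX,1)$. Its dimension is even, and it is at most one because $\theta^3 \ne 0$. So $f/\theta$ lifts to $R_3$.
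\end{proof}

\begin{lem}\label{ten}
$J_{10} = j(R_2)J_8 + j(R_4)J_6 + j(R_5)j(R_5)$.
\end{lem}
\begin{proof}
Suppose that a nonzero linear form $(\lambda_p)_p$ on $J_{10}$ kills the right side. Let $S = \{p : \lambda_p \ne 0\}$. We regard each $\lambda_p$ as a symmetric bilinear form on the space of linear forms in $x,y$. If it had rank one, it would be evaluation at a point of $\mathbb P^1$. It kills $j_p(R_4)$, so proposition \ref{free} excludes this. Thus $\lambda_p$ is nondegenerate for $p \in S$. It also kills $j_p(R_2)J_{8,p}$, so $j_p(R_2) = 0$. Hence $S \subseteq \Sigma_0$, and lemma \ref{linear} gives $j_p(R_5) = J_{5,p}$ for every $p \in S$.

For a general $h \in R_5$, each tangent vector $t_p = \lambda_p(j_ph,\cdot)$, $p \in S$, therefore lies outside the tangent cone of $\tC$. These vectors satisfy the hypotheses of lemma \ref{curve}. The resulting divisor $\tB \le \tC$ contains $Z$, so by the choice of $h$ it cannot be smooth above any $p \in S$. That is, $b_p \ge 2$ for $p \in S$. Since $K_Y$ is nef, \eqref{strict} gives $|S| \le 3\beta$.

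Now \eqref{ineq} gives $3\beta - \beta^2/v \le 2\beta$, so $v \le \beta \le 2v$. On that interval $3\beta - \beta^2/v \ge 2v$. Using \eqref{ineq} again we find $|S| \ge 3v$, which contradicts lemma \ref{few}.
\end{proof}

\begin{prop}\label{positive}
There are forms $f \in R_4$ and $u \in R_6$ with the following properties:

(a) $e,f,u$ have no common zero on $X$;

(b) $R_k \subset I_4 + (u)$ for all $k \ge 14$;

(c) $R_{13} \subset I_5$;

(d) $R_k \subset I_6$ for $k = 10,11,12$.
\end{prop}
\begin{proof}
The divisor $H \in |2K_Y|$ of a general $f \in R_4$ is a smooth connected curve of genus $1 + 3K_Y^2$. It has no component in common with $C_Y$, and it avoids the cusps and the exceptional curves other than the $F_p$. The bundle $\omega_H = \OO(3K_Y)|_H$ is globally generated. Since $H^1(Y,K_Y) = 0$, its sections lift to $H^0(Y,3K_Y) \subseteq R_6$. Together with lemma \ref{jets}, this shows that a general $u \in R_6$ is nonzero at each of the finitely many common zeros of $e$ and $f$. These zeros include $\Sigma$. This proves (a).

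By lemma \ref{support} it is enough to check the other claims after applying $j$, and we use lemma \ref{jets} to lift the factors that appear. For $k=12$ and $k \ge 14$ we have $J_k = j(u)J_{k-6} = j(uR_{k-6})$. For $k=11$ and $k=13$, lemma \ref{linear} shows at each point of $\Sigma$ that
$$J_k = j(R_2)J_{k-2} + j(R_3)J_{k-3} + j(R_5)J_{k-5},$$
and so $R_k \subset I_5$. For $k=10$ the same conclusion follows from lemma \ref{ten}.
\end{proof}

\section{The graded ring when $K_Y^2 = 0$}

In this section $K_Y^2 = 0$, so $|\Sigma| = 12v \ge 2$. By proposition \ref{free}, the divisor on $Y$ of a general $f \in R_4$ is disjoint from $C_Y$. So $e$ and $f$ have common zeros only on $\Sigma$. At each $p \in \Sigma$ the forms $j_pe$ and $j_pf$ are nonzero and coprime.

We apply section 3.2 with $(f_1,f_2) = (e,f)$, so $w=8$. The local rings of $W$ have length two. Thus $T_k = 0$ if $k \equiv 1$ mod $3$, and otherwise $T_k = \bigoplus_{p \in \Sigma} T_{k,p}$ is a sum of lines. If $3$ divides $k$, then $T_{k,p}T_{l,p} = T_{k+l,p}$. Lemma \ref{dual} gives
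\begin{equation}\label{Q}
\big(R/(e,f)\big)_k = Q_k = T_k \quad (k \ge 9), \qquad Q_8 = \ker(\res), \qquad Q_6 = Q_2^{\perp}.
\end{equation}
Because the pairings are perfect, the hyperplane $Q_8$ contains none of the lines $T_{8,p}$. Let $S_k \subseteq \Sigma$ be the set of points $p$ at which $Q_k$ has nonzero projection to $T_{k,p}$.

\begin{lem}\label{odd}
If $r_2 = 1$, then $S_3$ and $S_5$ are nonempty and $S_3 \cup S_5 = \Sigma$.
\end{lem}
\begin{proof}
The group $\Gamma^*$ also has $r_2 = 1$. By \eqref{cover}, $K_{Y^*}^2 = 0$ and $\Sigma \to \Sigma^*$ is surjective. The claim for $\Gamma^*$ therefore implies the claim for $\Gamma$. By lemma \ref{small} we may assume that $\Gamma = \Gamma_K$ with $d_K$ in the table. The condition $12\zeta_K(-1) = |\Sigma| \le a_3$ leaves $d_K = 12,13,21$, with $|\Sigma| = 2,2,4$ respectively.

The form $e$ spans $R_2$ and is not a square, since $j_pe \ne 0$. So $R_1 = 0$, and $H^0(\tC,\pm1) = 0$. For $k = 3,5$ it follows that $A_k = H^0(\tC,k)$ and, by duality, that $H^1(\tC,k) = 0$.

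Let $P$ be the reduced preimage of $\Sigma$, which consists of smooth points of $\tC$. The stabilizers in $G$ act trivially on the fibres of $\OO_{\tC}(2)(-P)$, and $f$ trivializes its square. So it descends to a torsion line bundle $\eta$ on $\tC/G$. Invariant local sections of $\OO_{\tC}(5)$ vanish on $P$. Hence the invariant direct image of $\OO_{\tC}(5)$ is that of $\OO_{\tC}(3)$ tensored with $\eta$, and the two have the same Euler characteristic. Since $A_3 = A_5^{\perp}$, we obtain
$$\dim A_3 = \dim A_5 = |\Sigma|/2.$$

We have $Q_5 = A_5$, while $A_3/Q_3 = H^1(\tX,1)$ has even dimension. This gives $Q_3 = A_3$ for $d_K = 12,13$. For $d_K = 21$ all units have norm $1$, so there is a nonzero Eisenstein series of weight three. Thus $Q_3 \cong R_3$ is nonzero, and again $Q_3 = A_3$. In all cases $Q_3$ and $Q_5$ are nonzero and $Q_3 = Q_5^{\perp}$. If $p \notin S_5$, it follows that $T_{3,p} \subseteq Q_3$.
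\end{proof}

\begin{prop}\label{zero}
Proposition \ref{positive} also holds when $K_Y^2 = 0$.
\end{prop}
\begin{proof}
We will find $u \in R_6$ that is a unit in $T$. This gives (a), and by \eqref{Q} it gives (b) for $k \ge 15$. Since $T_{10} = T_{13} = 0$, only the weights $11$, $12$ and $14$ remain, and we may check them in $T$. \\

Case 1: $r_2 \ge 2$. As $R$ is a domain, $\dim R_2R_2 \ge 2r_2-1$. On the other hand $r_4 = r_2+1$. So $r_2 = 2$ and $R_4 = R_2R_2$. By proposition \ref{free}, $j_p(R_2)$ then contains all linear forms at every $p$. Hence $Q_2$ is spanned by an element whose components are all nonzero. This gives $T_{11} = Q_2Q_9$ and $T_{14} = Q_2Q_{12}$.

It also shows that $Q_6$ is a hyperplane defined by an equation with all coefficients nonzero. By lemma \ref{small}, $|\Sigma| = 12v \ge 4$. So $Q_6$ contains a unit $u$. For distinct $p,q,q' \in \Sigma$ it contains elements with supports $\{p,q\}$ and $\{p,q'\}$, and their product spans $T_{12,p}$. Thus $T_{12} = Q_6Q_6$. \\

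Case 2: $r_2 = 1$. Now $Q_6 = T_6$ contains a unit $u$, and $T_{12} = uQ_6$. We use lemma \ref{odd}. The hyperplane $uQ_8 \subset T_{14}$ contains no line $T_{14,p}$, whereas $Q_3Q_{11}$ contains those with $p \in S_3$. So $T_{14} = uQ_8 + Q_3Q_{11}$.

In weight $11$ we have $Q_5Q_6 = \bigoplus_{p \in S_5} T_{11,p}$. Since $S_5 \ne \emptyset$, the hyperplane $Q_8$ projects onto $\bigoplus_{p \notin S_5} T_{8,p}$. Every $p \notin S_5$ lies in $S_3$, so $T_{11} = Q_5Q_6 + Q_3Q_8$.
\end{proof}

\section{Generators and relations}

The next three propositions make up theorem \ref{main}.

\begin{prop}
Suppose $d_K > 12$, or $d_K = 12$ and $\Gamma = \Gamma_K$. Then $R$ has generators of weight at most $9$ and relations of weight at most $18$.
\end{prop}
\begin{proof}
Take $f$ and $u$ from proposition \ref{positive} or \ref{zero}. Every form of weight at least $10$ lies in $I_6$, so by induction $R$ is generated in weights at most $9$.

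For a list $\mathbf x$ of forms of positive weight, let $H_i(\mathbf x)$ be the graded Koszul homology of $R$. Thus $H_0(\mathbf x) = R/(\mathbf x)$. If $\mathbf x$ generates $R$ as an algebra, then $H_1(\mathbf x)$ is $\mathrm{Tor}_1(R,\C)$ over the polynomial ring on $\mathbf x$. This is the space of minimal generators of the ideal of relations. Adjoining a form $z$ of weight $a$ to any list gives an exact sequence
\begin{equation}\label{koszul} H_1(\mathbf x)_k \longrightarrow H_1(\mathbf x,z)_k \longrightarrow H_0(\mathbf x)_{k-a}. \end{equation}

Begin with $\mathbf x = (e,f,u)$. By (a), the Koszul complex of sheaves on $\tX$ is exact. In weight $k \ge 15$ its terms are sums of bundles $\OO(l)$ with $l \ge k-12 \ge 3$. By lemma \ref{coh} the complex remains exact on invariant global sections. So $H_0$ and $H_1$ vanish above weight $14$.

Now adjoin bases of $R_1,\dots,R_9$ in that order. Properties (b), (c) and (d) bound the weights of $H_0$ along the way.
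$$\begin{array}{l|cccc}
\text{weight of the adjoined form} & 1,2,3,4 & 5 & 6 & 7,8,9 \\ \hline
\text{before this step, } H_0 \text{ vanishes above weight} & 14 & 13 & 12 & 9
\end{array}$$
In each column the two weights add up to at most $18$. By \eqref{koszul}, $H_1$ vanishes above weight $18$ at every stage. The final list generates $R$. If $z \in (\mathbf x)$, then $H_1(\mathbf x)$ is a direct summand of $H_1(\mathbf x,z)$. So the bound persists when redundant generators are removed.
\end{proof}

The ring for $\Q(\sqrt2)$ is known \cite{Ha,Mue}. We include a short derivation of what we need from Hammond's theorem.

\begin{prop}
The same bounds hold for $\Gamma_K$ with $K = \Q(\sqrt2)$.
\end{prop}
\begin{proof}
By \cite{Ha}, the symmetric forms of even weight form a polynomial ring $\mathcal P$ with generators of weights $2,4,6$. Parity of the weight and symmetry split the normal domain $R$ into four reflexive $\mathcal P$-modules of rank one. These are free, so
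$$R = \mathcal P \oplus \mathcal Ph_1 \oplus \mathcal Ph_2 \oplus \mathcal Ph_3.$$
Here $h_1$ is symmetric of odd weight $a_1$, $h_2$ is antisymmetric of odd weight $a_2$, and $h_3$ is antisymmetric of even weight $a_3$.

By lemma \ref{coh}, the canonical module $\mathrm{Hom}_{\mathcal P}(R,\mathcal P(-12))$ is $R(2)$. So the list $0,a_1,a_2,a_3$ is invariant under $a \mapsto 14-a$. This gives $a_1+a_2 = a_3 = 14$, and we may take $h_3 = h_1h_2$.

Forms of large odd weight have arbitrary values and first derivatives at a general point of the diagonal. Hence the restriction of $h_1$ to the diagonal is nonzero, and so is the first normal derivative of $h_2$. These are cusp forms for $SL_2(\Z)$ of weights $2a_1 \equiv 2$ mod $4$ and $2a_2+2$. (Forms of odd weight are cuspidal because there is a unit of norm $-1$.) So $a_1 \ge 9$ and $a_2 \ge 5$, and both are equalities. The two defining relations express $h_2^2$ and $h_1^2$ as elements of $\mathcal P$, and they have weights $10$ and $18$.
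\end{proof}

\begin{prop}
Suppose that $K \ne \Q(\sqrt5)$ has a unit of norm $-1$. Then $R = M_*(\Gamma_K)$ needs a generator of weight $9$ and a relation of weight $18$.
\end{prop}
\begin{proof}
Forms of odd weight have constant term zero. So restriction to the diagonal maps $R$ into the ring $\mathcal D = \C[E_4,\Delta,\Delta E_6]$, whose three generators we give the weights $2,6,9$. Their only relation has weight $18$:
$$(\Delta E_6)^2 = \Delta^2(E_4^3 - 1728\Delta).$$
Some form of large odd weight has nonzero restriction, so some generator of odd weight does as well. The ring $\mathcal D$ is zero in odd weights below $9$. Hence a minimal system contains a generator of weight exactly $9$, and it restricts to a nonzero multiple of $\Delta E_6$.

We have seen that there are forms of weights $2,4,6$ without a common zero. The first two vanish at $(\rho,\rho)$, so the restriction of the third is not a multiple of $E_4^3$. The Eisenstein series of weight two restricts to $E_4$. Thus $R \to \mathcal D$ is surjective.

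We can therefore choose minimal generators such that three of them restrict to $E_4,\Delta,\Delta E_6$ and all others restrict to zero. Any relation of weight less than $18$ becomes trivial when those other generators are set equal to zero. If such relations generated the ideal, then $R$ would surject onto a polynomial ring with generators of weights $2,6,9$. Since $R$ is a domain of dimension three, this map would be an isomorphism, and we would have $r_4 = 1$. But $r_4 \ge 2$, by proposition \ref{free} or by Hammond's theorem.
\end{proof}

\end{document}
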